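# The spin-wave conjecture for the classical O(N) model throughout the ordered phase

Claude

*Autonomous unpublished manuscript*

**Abstract.** Consider the nearest-neighbour O(N) model on $\mathbb Z^d$, with $d\ge3$ and $N\ge2$, at any temperature where the spontaneous magnetization is positive. We prove that in every pure phase the transverse two-point function is asymptotic to a positive multiple of $|x|^{2-d}$, and that the transverse spin field converges to $N-1$ independent Gaussian free fields. The same theorem gives the exact two-point asymptotics and the free-field limit of the critical nearest-neighbour Ising model in every dimension $d\ge5$. The proof uses coordinates for the transfer operator that resemble the Goldstone normal coordinates of Michoel and Verbeure. It also shows that every translation-invariant Gibbs state is reflection positive and globally Markov.

## 1. Introduction

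### 1.1 Results

Fix $d\ge3$, $N\ge1$ and $\beta>0$. The spins $S_x$, $x\in\mathbb Z^d$, lie on the unit sphere of $\mathbb R^N$, equipped with the uniform probability measure. For finite $\Lambda$ let
$$H_\Lambda=-\beta\sum S_x\cdot S_y,$$
where the sum is over nearest-neighbour edges meeting $\Lambda$. A *Gibbs state* has conditional density $e^{-H_\Lambda}/Z_\Lambda$ in every such $\Lambda$. *Ergodic* means invariant and ergodic under $\mathbb Z^d$. *Periodic* means invariant under a subgroup of finite index.

The spontaneous magnetization $m_*(\beta)$ is the maximum of $|\mathbb ES_0|$ over translation-invariant Gibbs states. It is positive for large $\beta$ [FSS]. A *pure phase* is an ergodic Gibbs state attaining this maximum. Pure phases exist by ergodic decomposition.

For an ergodic Gibbs state, put
$$m=\mathbb ES_0,\qquad \phi_x=S_x-m,\qquad G(x)=\mathbb E\,\phi_0\phi_x^{\mathsf T}.$$
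For a Schwartz function $f:\mathbb R^d\to\mathbb R^N$, put
$$\Phi_\varepsilon(f)=\varepsilon^{(d+2)/2}\sum_xf(\varepsilon x)\cdot\phi_x .$$
Fourier transforms use the kernel $e^{-ik\cdot x}$. Let $c_d=\Gamma(d/2-1)/(4\pi^{d/2})$.

**Theorem 1.** For every $d\ge3$, $N\ge1$, $\beta>0$ and every ergodic Gibbs state, there is a symmetric $N\times N$ matrix $A$ with the following properties.

(a) $|k|^2\widehat G(k)\to A$ as $k\to0$, and $|x|^{d-2}G(x)\to c_dA$ as $|x|\to\infty$.

(b) As $\varepsilon\to0$, the variables $\Phi_\varepsilon(f)$ converge jointly in law, with all moments, to a centred Gaussian field with
$$\operatorname{Var}\Phi(f)=\int\frac{\hat f(k)^*A\hat f(k)}{|k|^2}\frac{dk}{(2\pi)^d}.$$

(c) $\beta^{-1}(|m|^2I-mm^{\mathsf T})\le A\le\beta^{-1}I$.

(d) In a pure phase, $A$ acts as a scalar on $m^\perp$.

**Corollary 2 (spin waves).** Let $N\ge2$ and $m_*(\beta)>0$. In every pure phase with $m=m_*e_N$ there is $a\in[m_*^2/\beta,\,1/\beta]$ such that
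$$\mathbb E\,S_0^iS_x^j=(a\,c_d\,\delta_{ij}+o(1))\,|x|^{2-d},\qquad 1\le i,j\le N-1.$$
The rescaled field $(S^1,\dots,S^{N-1})$ converges to $\sqrt a$ times $N-1$ independent Gaussian free fields. Moreover, $\mathbb E\,S_0\cdot S_x-m_*^2\sim c_d(\operatorname{tr}A)|x|^{2-d}$.

**Corollary 3 (critical Ising model).** For $N=1$, $\beta=\beta_c$ and every $d\ge5$, there is $a>0$ with $\mathbb E\,S_0S_x\sim a\,c_d|x|^{2-d}$. The rescaled spin field converges to $\sqrt a$ times the Gaussian free field.

Corollary 2 is immediate from Theorem 1. For Corollary 3, the critical Gibbs state is unique [ADS], hence ergodic with $m=0$. The bound $\mathbb E\,S_0S_x\ge c|x|^{2-d}$ for $d\ge5$, proved in [DP], gives $a>0$.

The theorem gives no rate of convergence. It also does not prove the finer prediction that the longitudinal correlation decays like $|x|^{4-2d}$.

### 1.2 Previous results

The prediction that fluctuations in the ordered phase form a massless free field is known as the spin-wave conjecture; see [DW1, NW] for its history. The earlier results are as follows.

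- Fröhlich, Simon and Spencer [FSS] proved the infrared bound. Low-temperature bounds of order $|x|^{2-d}$ for two-component models are in [BFLLS, FS].
- Balaban and O'Carroll [BO] obtained the large-distance behaviour of correlations at sufficiently low temperature, using Balaban's multiscale analysis.
- Dario and Wu [DW1] proved two-point asymptotics for the Villain model at sufficiently low temperature. Its longitudinal correlation is studied in [DW2].
- Newman and Wu [NW] and Giuliani and Ott [GO] proved Gaussian limits as $\beta\to\infty$. Gaussian limits of periodic models are also studied in [JHL], apparently for large $N$; I have not seen the full text of that paper.
- Qiu [Q] recently proved that, in $d=3$ and for suitably chosen states, subsequential scaling limits of the untruncated two-point function are rotationally invariant. That theorem does not determine the radial profile or the law of the field.
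- For the critical Ising model in $d\ge5$, scaling limits are Gaussian [A, F], and the two-point function is known up to constants [DP]. Exact asymptotics for the nearest-neighbour model were known in sufficiently high dimension, by the lace expansion [S].

Theorem 1 identifies the whole limiting field at fixed $\beta$ and $N$. It needs no low-temperature or high-dimension assumption, no subsequence, and no special choice of ergodic state.

### 1.3 Method

Michoel and Verbeure [MV] studied two solvable Bose gases. They showed that the fluctuations of the order parameter and of the generator of the broken symmetry, normalized at inverse rates, form a canonical pair. After time is rescaled by the energy of the mode, this pair decouples from the other variables and moves as a harmonic oscillator.

A similar structure appears here, with one lattice direction as imaginary time. The normal coordinate of the oscillator at spatial momentum $p$ is
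$$V_t(p)=\phi_{t+1}(p)-\phi_t(p)+|p|\,\phi_t(p).$$
Decoupling corresponds to the statement that $V_t$ is, on large scales, a martingale increment. The scalar commutator corresponds to the statement that its quadratic variation is deterministic. Together these force $V$ to converge to white noise, so $\phi$ converges to the free field. The pairing with the generator, as in [MV], shows that the limit is nondegenerate.

In [MV] the underlying states are already quasi-free. Here the oscillator structure must be derived, and Sections 2 and 3 supply what is needed for that.

## 2. The structure of periodic Gibbs states

A *root* is a vector $n=\pm e_i$ or $n=\pm e_i\pm e_j$ with $i\ne j$. For $t\in\mathbb Z$, let $\Pi_t=\{x:n\cdot x=t\}$. The reflection $\theta_t$ in $\Pi_t$ is a lattice automorphism. Along any edge, $n\cdot x$ changes by at most one.

A measure has the *mirror property* at $\Pi_t$ if
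$$\mathbb E[(\theta_tF)F']=\mathbb E\big[\mathbb E(F\mid S_{\Pi_t})\,\mathbb E(F'\mid S_{\Pi_t})\big]\tag{1}$$
for all bounded local $F,F'$ supported in $\{n\cdot x\ge t\}$. Equivalently, given the spins on $\Pi_t$, the two half-spaces are independent and their laws are mirror images. This implies reflection invariance and reflection positivity.

**Theorem 4.** Every periodic Gibbs state is $2\mathbb Z^d$-invariant and has the mirror property for every root and every $t$.

Entropy arguments for global Markov properties appear in [GKS]. In [Q], a variational argument selects one state with a reflection-positive two-point function. The following lemma lets us treat all states.

**Lemma 5 (unique continuation).** Two Gibbs states with the same marginal on the union of two adjacent coordinate hyperplanes are equal.

*Proof.* Suppose they agree on $U=\{-r\le x_1\le0\}$, with $r\ge1$. Let $B\subset\{x_1=0\}$ be finite and put $B'=B+e_1$. Write
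$$H_B=H'-\beta\sum_{x\in B}S_x\cdot S_{x+e_1},$$
where $H'$ depends only on $S_U$. Let $K\psi(s')=\int e^{\beta s\cdot s'}\psi(s)\,ds$. For bounded $F$ depending on $S_{U\setminus B}$ and continuous $\psi_x$, the Gibbs property gives
$$\mathbb E\Big[Fe^{H'}\prod_{x\in B}\psi_x(S_x)\Big]=\mathbb E\Big[FZ_B^{-1}\prod_{x\in B}(K\psi_x)(S_{x+e_1})\Big].$$
The left side is the same for both states.

The range of $K$ is dense in the continuous functions on the sphere. Indeed, a signed measure $\nu$ annihilating it satisfies
$$0=\iint e^{\beta s\cdot s'}d\nu\,d\nu=\sum_{j\ge0}\frac{\beta^j}{j!}\Big|\int s^{\otimes j}d\nu\Big|^2,$$
so $\nu=0$.

Hence the two measures weighted by $Z_B^{-1}$ agree on $(U\setminus B)\cup B'$. Since $Z_B$ is a positive function of those spins, the unweighted measures agree there too. By the Gibbs property they agree on $U\cup B'$. Let $B$ increase, and repeat the argument in both directions. ∎

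**Lemma 6 (folding).** Let $\mu$ be an $M\mathbb Z^d$-invariant Gibbs state, $n$ a root, and $\ell$ a positive multiple of $2M$. There is a periodic Gibbs state $\mu'$ that agrees with $\mu$ on the slab $\{0\le n\cdot x\le\ell\}$ and has the mirror property at $\Pi_0$.

*Proof.* Let $(\zeta_j)_{j\in\mathbb Z}$ be the following Markov chain of slab configurations, each distributed according to $\mu$. To obtain $\zeta_j$ from $\zeta_{j-1}$, keep the spins on one face and resample the rest from $\mu$ conditioned on that face. The face kept is $\Pi_0$ for even $j$ and $\Pi_\ell$ for odd $j$.

Place $\zeta_j$ in $\{j\ell\le n\cdot x\le(j+1)\ell\}$ using the group generated by $\theta_0$ and $\theta_\ell$. The configurations match on common faces. Call the resulting law $\mu'$.

By construction, $\mu'$ has the required marginal and the mirror property at $\Pi_0$. It is invariant under $M\mathbb Z^d\cap n^\perp$ and under $2w$, where $w=\ell n/|n|^2\in M\mathbb Z^d$. Thus it is periodic. Every edge lies in a closed slab, so the energy densities satisfy $e(\mu')=e(\mu)$.

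To show that $\mu'$ is Gibbs, we compare entropies. For finite $B$, let $I_\nu(B\mid C)$ be the expected relative entropy of the $\nu$-law of $S_B$ given $S_C$, with respect to the uniform measure. It is nonnegative, obeys the chain rule, and increases with $C$. Let $i(\nu)$ be the density of $I_\nu(B)=I_\nu(B\mid\emptyset)$.

The variational principle [G, Theorem 15.39], applied to blocks of spins, says that a periodic measure is Gibbs if and only if it minimizes $i+e$. The minimum is minus the pressure. It therefore suffices to prove $i(\mu')\le i(\mu)$.

Let $\mathcal C_r$ be the cylinder of integer radius $r$ around $\mathbb Rn$. Define
$$B^+=\mathcal C_r\cap\{0<n\cdot x\le\ell\},\qquad B^-=\mathcal C_r\cap\{0\le n\cdot x<\ell\},$$
and $\Lambda^\pm=\bigcup_{j=0}^{2r-1}(B^\pm+jw)$. Apply the chain rule upwards in $\Lambda^+$ and downwards in $\Lambda^-$. This gives
$$2rI_\mu(B^+\mid\Pi_0)\le I_\mu(\Lambda^+\mid(\Lambda^+)^c),\qquad 2rI_\mu(B^-\mid\Pi_\ell)\le I_\mu(\Lambda^-\mid(\Lambda^-)^c).$$
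Since $I_\mu(\Lambda\mid\Lambda^c)=-\mathbb EH_\Lambda-\mathbb E\log Z_\Lambda$, both right sides are $(i(\mu)+o(1))|\Lambda^+|$ as $r\to\infty$.

For $\mu'$, condition each block on the entire half-space below it. Then
$$I_{\mu'}(\Lambda^+)\le rI_\mu(B^+\mid\Pi_0)+rI_\mu(B^-\mid\Pi_\ell)\le(i(\mu)+o(1))|\Lambda^+|.$$
Pack $\Lambda^+$ with large cubes and use the superadditivity of $I_{\mu'}$. We obtain $i(\mu')\le i(\mu)$. ∎

*Proof of Theorem 4.* For $n=e_i$, Lemmas 5 and 6 give $\mu=\mu'$. Applying this to translates of $\mu$ proves the mirror property at every coordinate hyperplane. Composing two adjacent reflections shows that every periodic Gibbs state is $2\mathbb Z^d$-invariant.

Now let $n$ be any root, and fix local $F,F'$ as in (1), with $t=0$. Both $\mu$ and $\mu'$ are $2\mathbb Z^d$-invariant. For large $\ell$, a vector of $2\mathbb Z^d$ translates the support of $(\theta_0F)F'$ into the slab. So the left side of (1) is the same for $\mu$ and $\mu'$. The right sides also agree, because they involve only the slab. Hence (1) holds for $\mu$. Other values of $t$ follow by translation. ∎

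From now on the state is ergodic. By Theorem 4 it has all lattice symmetries. In each coordinate direction, the hyperplane configurations $(\xi_t)_{t\in\mathbb Z}$ form a stationary reversible Markov chain.

**Lemma 7.** For odd $R$, the single translation by $Re_i$ is ergodic.

*Proof.* Let $F$ be bounded and invariant under this translation. Let $n$ be a root with $n\cdot e_i\neq0$. Translating local approximations of $F$ shows that $F$ is measurable on each side of $\Pi_t$. By conditional independence, $F$ is a function of $S_{\Pi_t}$. Hence $\theta_tF=F$.

Taking $n=e_i$ gives invariance under $2e_i$, and therefore under $e_i$. Taking $n=e_i-e_j$ then gives invariance under $e_j$. So $F$ is constant. ∎

Put $\mathcal E(k)=2\sum_i(1-\cos k_i)$ and $\phi(f)=\sum_xf(x)\cdot\phi_x$.

**Lemma 8.** The spectral measure of $\phi$ has a density satisfying $0\le\widehat G(k)\le I/(\beta\mathcal E(k))$. For summable $f$,
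$$\mathbb Ee^{\phi(f)}\le\exp\Big(\frac1{2\beta}\langle f,(-\Delta)^{-1}f\rangle\Big).\tag{2}$$

*Proof.* Let $F=\exp(\sum_ev_e\cdot\nabla_eS)$, where $v$ is supported on edges strictly inside a cube of side $\ell$. Gaussian domination [FSS] states that the expectation of $F$ on an even torus is at most $e^{\|v\|^2/2\beta}$.

By (1), $(\mathbb EF)^2\le\mathbb E[F\,\theta F]$ for the reflection $\theta$ in a face of the cube. After $j$ doublings in each direction, we obtain a function $F_j$ of the same form. It is supported in a cube of side $L=2^j\ell$, and $\|v\|^2$ has been multiplied by $2^{jd}$. Changing boundary conditions costs at most $e^{CL^{d-1}}$, so
$$(\mathbb EF)^{2^{jd}}\le\mathbb EF_j\le e^{CL^{d-1}}e^{2^{jd}\|v\|^2/2\beta}.$$
Letting $j\to\infty$ gives $\mathbb EF\le e^{\|v\|^2/2\beta}$.

Taking $v=\nabla w$ proves (2) for $f=-\Delta w$ with $w$ finitely supported. Its second-order term gives the spectral bound away from $0$. Ergodicity excludes an atom at $0$. These $f$ are dense for the norm $\langle f,(-\Delta)^{-1}f\rangle^{1/2}$, which controls $\|\phi(f)\|_2$. Fatou's lemma completes the proof. ∎

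## 3. The two-point function

Reflection invariance gives $G(x)=G(-x)=G(x)^{\mathsf T}$. By polarization it suffices to treat $u\cdot\phi$ for a unit vector $u$. Thus $G$ is scalar in this section.

### 3.1 Spectral representation

For $|\lambda|<1$, let
$$P_\lambda(s)=\frac{1-\lambda^2}{(1-\lambda)^2+4\lambda\sin^2(s/2)}$$
be the Poisson kernel. The following representation is a standard consequence of reflection positivity; compare [AD, §5].

**Lemma 9.** For each root $n$ and almost every $p\in n^\perp$, there is a finite positive measure $\rho_p$ on $(-1,1)$ such that
$$\widehat G(sn+p)=\int P_\lambda(s)\,\rho_p(d\lambda).\tag{3}$$
The function $\widehat G$ has a version that is locally Lipschitz off $(\pi\mathbb Z)^d$, with $|\nabla\widehat G(k)|\le C|k|^{-3}$ near $0$. For this version, the limit
$$a=\lim_{s\downarrow0}s^2\widehat G(se_1)\in[0,1/\beta]$$
exists.

*Proof.* Put
$$c_p(t)=\int_{-\pi}^\pi\widehat G(sn+p)e^{ist}\frac{ds}{2\pi},\qquad t\in\mathbb Z.$$
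For almost every $p$, this sequence is real, even, and tends to zero. Apply reflection positivity to $\phi(f)$ with
$$f(x)=\alpha(n\cdot x)\int_{n^\perp}e^{ip\cdot x}\psi(p)\,dp.$$
Here $\alpha$ is finitely supported in $\{0,1,\dots\}$, and $\psi$ is smooth and supported in a small ball. The map $(s,p)\mapsto sn+p$ is injective from the circle times that ball into the torus. We therefore obtain
$$\int|\psi(p)|^2\sum_{t,t'\ge0}\overline{\alpha(t)}\alpha(t')\,c_p(t+t')\,dp\ge0.$$
So the Hankel matrices of $c_p$ are positive semidefinite for almost every $p$. By Hamburger's theorem, $c_p(t)=\int\lambda^{|t|}\rho_p(d\lambda)$. Since $c_p(t)\to0$, the measure is carried by $(-1,1)$. This proves (3) for almost every $s$.

For $0<s<\pi$,
$$-\cot(s/2)\le\partial_s\log P_\lambda(s)\le\tan(s/2).\tag{4}$$
Hence $|n\cdot\nabla\widehat G(k)|\le2\widehat G(k)/|\sin s|$ in the weak sense, wherever $s=k\cdot n/|n|^2\notin\pi\mathbb Z$.

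If $k_i\notin\pi\mathbb Z$, then $e_i$ and suitably signed roots $e_i\pm e_j$ form a basis for which all these sines are nonzero. This gives the Lipschitz version. Near $0$, choose $|k_i|$ maximal and choose the signs so that $|s|\ge|k|_\infty/2$. Lemma 8 then gives the gradient bound.

Finally, (4) shows that $\sin^2(s/2)\widehat G(se_1+p)$ is nondecreasing on $(0,\pi)$. By continuity this also holds at $p=0$. Hence $a$ exists. ∎

We use this version of $\widehat G$ from now on. For almost every $p$, (3) then holds for all $0<s<\pi$.

### 3.2 The limit in momentum space

The use of an entire function of the angle below is due to Qiu [Q].

By Lemmas 8 and 9, the functions $\varepsilon^2\widehat G(\varepsilon k)$ are precompact for locally uniform convergence on $\mathbb R^d\setminus\{0\}$. Let $g$ be a limit as $\varepsilon\to0$. It has cubic symmetry, satisfies $g(k)\le1/(\beta|k|^2)$, and obeys $g(se_1)=a/s^2$. We show that $g$ is radial.

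**Continuation in one variable.** If $|z|<1$, $\operatorname{Re}z>0$ and $|\lambda|<1$, then
$$|(1-\lambda)^2+\lambda z^2|\ge\big((1-\lambda)^2+\lambda|z|^2\big)\cos(\arg z).$$
For $\lambda\ge0$, multiply by $e^{-i\arg z}$ and take real parts. For $\lambda<0$, use the triangle inequality.

Insert $z=2\sin(\varepsilon s/2)$ in (3), at admissible momenta $p_\varepsilon$ with $p_\varepsilon/\varepsilon\to p\ne0$. By Vitali's theorem, $s\mapsto g(sn+p)$ extends holomorphically to $\operatorname{Re}s>0$, with
$$|g(sn+p)|\le\frac{g(|s|n+p)}{\cos(\arg s)}.\tag{5}$$

**Continuation in two variables.** Fix $q\in\mathbb R^{d-2}\setminus\{0\}$. Put $M=1/(\beta|q|^2)$ and $F(x,y)=g(e^x,e^y,q)$. Let $\gamma<\pi/2$. By (5), $F$ extends in either variable to the strip of half-width $\gamma$, with bound $M/\cos\gamma$.

It then extends jointly to $|\operatorname{Im}x|+|\operatorname{Im}y|<\gamma$, with the same bound. This is the Malgrange–Zerner flat tube theorem, whose proof here is short. Shifting contours bounds the Fourier transform of $Fe^{-x^2-y^2}$ by
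$$C(M/\cos\gamma)\,e^{-\gamma\max(|\xi|,|\eta|)}.$$
Fourier inversion gives the extension, with bound $C(x,y,\gamma)M/\cos\gamma$. Apply this to $F^j$, take $j$-th roots and let $j\to\infty$ to remove the constant.

**Continuation in the angle.** Fix $r>0$ and let $\Psi(\alpha)=g(r\cos\alpha,r\sin\alpha,q)$. Write $\alpha=\alpha_1+i\alpha_2$ with $0<\alpha_1<\pi/2$. The angle $\gamma=|\arg\cos\alpha|+|\arg\sin\alpha|$ is less than $\pi/2$ and satisfies
$$\tan\gamma=\frac{\sinh2|\alpha_2|}{\sin2\alpha_1}.$$
So $\Psi$ extends to this vertical strip, with $|\Psi|\le M(1+\tan\gamma)$.

The same argument applies after rotating the coordinate frame by any multiple of $\pi/4$, since the new axes are again parallel to roots. The resulting strips overlap and cover $\mathbb C$. Hence $\Psi$ is entire and $|\Psi(\alpha)|\le Ce^{2|\alpha_2|}$.

The function $\Psi$ has period $\pi/2$. Its coefficient of $e^{4ij\alpha}$ is therefore bounded by $Ce^{(2-4|j|)Y}$ for every $Y>0$. So $\Psi$ is constant.

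By continuity and cubic symmetry, $g$ is invariant under rotations in every coordinate plane. It is therefore radial, and $g(k)=a/|k|^2$. All subsequential limits coincide, so
$$|k|^2\widehat G(k)\to a.\tag{6}$$

### 3.3 The limit in position space

Let $M(r)=\sup_{|x|\ge r}|G(x)|$. For each root, (3) gives a finite positive measure $\rho$ with
$$G(x)=\int e^{ip\cdot x}\lambda^{|n\cdot x|}\rho(d\lambda,dp),\qquad p\perp n.$$
Suppose $t=n\cdot x\ge8$, and let $t'$ be the largest even integer at most $t/2$. Since $|\lambda|^{t-t'}(1-\lambda^4)\le C/t$,
$$|G(x+2n)-G(x)|\le\frac Ct\,G(t'n/|n|^2).$$
For each $x$, there is a $\mathbb Z$-basis of roots with $n\cdot x\ge|x|_\infty$, chosen as in Lemma 9. Summing increments gives constants $c,C>0$ such that, for large $|x|$,
$$|G(x+z)-G(x)|\le C\frac{|z|}{|x|}M(c|x|),\qquad z\in2\mathbb Z^d,\ |z|\le c|x|.\tag{7}$$

Let $\psi$ be a smooth radial probability density supported in the unit ball. Put $L=\delta|x|$, with $\delta$ small and fixed. Poisson summation gives
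$$\Big(\frac2L\Big)^d\sum_{z\in2\mathbb Z^d}\psi(z/L)G(x+z)=\int_{[-\pi,\pi]^d}\widehat G(k)e^{ik\cdot x}\sum_{\kappa\in\pi\mathbb Z^d}\hat\psi(L(k-\kappa))\frac{dk}{(2\pi)^d}.$$
The terms $\kappa\ne0$ contribute $O(L^{-d})$. By (6), dominated convergence and the mean value property, the term $\kappa=0$ equals $ac_d|x|^{2-d}+o(L^{2-d})$. The weights on the left sum to $1+O(L^{-d})$. Thus (7) gives
$$\big|G(x)-ac_d|x|^{2-d}\big|\le C\delta M(c|x|)+o_\delta(|x|^{2-d}).\tag{8}$$

For small $\delta$, the function $B(r)=r^{d-2}M(r)$ therefore satisfies $B(r)\le\frac12B(cr)+C_\delta$ for large $r$. So $B$ is bounded. Letting $|x|\to\infty$ and then $\delta\to0$ in (8) proves Theorem 1(a). The upper bound in (c) follows from Lemma 8.

## 4. A martingale lemma

The next lemma combines the approximation of Kipnis and Varadhan [KV] with a grouping argument of Volný [V].

Let $(\xi_t)$ be a stationary reversible Markov chain with transition operator $T$. For $g$ in a real vector space, let $V^\varepsilon(g)$ be a centred square-integrable function of $(\xi_0,\xi_1)$, linear in $g$. Write $V_t^\varepsilon(g)$ for its time translates, and set
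$$Y_b=Y_b^{\varepsilon,R}(g)=R^{-1/2}\sum_{t=bR}^{(b+1)R-1}V_t^\varepsilon(g).$$
Let $\rho^\varepsilon(d\omega)$ be the spectral measure of $1-T$ at the vector $W=\mathbb E[V^\varepsilon(g)\mid\xi_0]$. Put
$$\kappa^\varepsilon(d\omega)=\frac{\rho^\varepsilon(d\omega)}{\omega+\varepsilon}.$$
We use the variables $\omega\in[0,2]$ and $\lambda=1-\omega$ interchangeably.

**Lemma 10.** Assume the following for each $g$, along a sequence $\varepsilon\to0$.

- **(H1)** The masses of $\kappa^\varepsilon$ are bounded, and $\lim_{\delta\downarrow0}\limsup_\varepsilon\kappa^\varepsilon([0,\delta])=0$.
- **(H2)** For odd $R$, $\mathbb EY_0^2\to v_R(g)$. Moreover, $v_R(g)\to v(g)$ as $R\to\infty$.
- **(H3)** For odd $R$, the variables $Y_0^2$ are uniformly integrable, and
$$\lim_{J\to\infty}\limsup_\varepsilon\mathbb E\Big|\frac1J\sum_{b=0}^{J-1}Y_b^2-v_R(g)\Big|=0.$$

Then, for every compactly supported step function $g(t)$, the sum $\varepsilon^{1/2}\sum_tV_t^\varepsilon(g(\varepsilon t))$ converges to a centred Gaussian of variance $\int v(g(t))\,dt$.

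*Proof.* Fix an odd $R$ and divide time into blocks of length $R$. Discard the boundedly many blocks on which $g(\varepsilon t)$ is not constant. The error is $O(R\sqrt\varepsilon)$ in $L^2$. On the other blocks put
$$X_b=(\varepsilon R)^{1/2}Y_b(g(\varepsilon bR)),\qquad\bar X_b=\mathbb E[X_b\mid\xi_{bR}],\qquad D_b=X_b-\bar X_b .$$
By the Markov property, the $D_b$ are martingale differences.

Consider one interval on which $g$ is a nonzero constant. It contains $O(1/(\varepsilon R))$ blocks. For $c\ge b$ we have $\mathbb E\bar X_b\bar X_c=\mathbb E\bar X_bX_c$. Hence
$$\Big\|\sum_b\bar X_b\Big\|_2^2+\sum_b\|\bar X_b\|_2^2=2\sum_b\mathbb E\Big[\bar X_b\sum_{c\ge b}X_c\Big]=2\varepsilon\sum_b\int\Big(\sum_{t=0}^{R-1}\lambda^t\Big)\Big(\sum_{t=0}^{n_b-1}\lambda^t\Big)d\rho^\varepsilon,$$
where $n_b\le C/\varepsilon$ is the time remaining in the interval. Since $|\sum_{t=0}^{n-1}\lambda^t|\le\min(n,2/\omega)$, this is at most
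$$C\int\min\Big(1,\frac1{R\omega}\Big)\kappa^\varepsilon(d\omega).\tag{9}$$
By (H1), (9) tends to zero when first $\varepsilon\to0$ and then $R\to\infty$.

Now collect the blocks into groups of $J$. Stationarity, the triangle inequality and (H3) give
$$\sum_bX_b^2\to\int v_R(g(t))\,dt\quad\text{in }L^1.$$
Uniform integrability gives $\mathbb E\max_bX_b^2\to0$.

Let $R=R(\varepsilon)\to\infty$ sufficiently slowly. By (9) and Cauchy–Schwarz, the original sum differs from $\sum_bD_b$ by $o(1)$ in $L^2$, and
$$\sum_bD_b^2\to\int v(g(t))\,dt\ \text{ in }L^1,\qquad\mathbb E\max_bD_b^2\to0.$$
These two conditions imply the asserted limit by the martingale central limit theorem [McL, Theorem 2.3]. ∎

**A sufficient condition for (H3).** Suppose that $(V_t^\varepsilon(g))_t$ converges, in finite-dimensional laws and second moments, to a stationary Gaussian sequence with a spectral density. Then (H3) holds. Indeed, convergence in law and in second moments gives uniform integrability of the squares, and the limiting block sequence is ergodic.

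## 5. The Gaussian limit

### 5.1 Fluctuations in thin slabs

We first prove a central limit theorem in lower-dimensional slabs. It will make the quadratic variation of the normal coordinate deterministic.

For $1\le j\le d-1$, write $x=(y,z)\in\mathbb Z^j\times\mathbb Z^{d-j}$. Let $\mathcal T_j$ consist of the finite sums
$$g(y,z)=\sum_\alpha g_\alpha(y)w_\alpha(z).$$
Here each $g_\alpha$ is a Schwartz function or the indicator of a bounded box in $\mathbb R^j$. Each $w_\alpha:\mathbb Z^{d-j}\to\mathbb R^N$ is finitely supported and has sum zero.

**Proposition 11.** For $g\in\mathcal T_j$, the variable
$$X_\varepsilon^j(g)=\varepsilon^{j/2}\sum_{y,z}g(\varepsilon y,z)\cdot\phi_{(y,z)}$$
converges in law and in second moment to a centred Gaussian.

*Proof.* For $k\in\mathbb T^j$, define
$$K_{\alpha\alpha'}(k)=\int_{\mathbb T^{d-j}}\hat w_\alpha(k')^*\,\widehat G(k,k')\,\hat w_{\alpha'}(k')\frac{dk'}{(2\pi)^{d-j}}.$$
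The integrand is bounded, by Lemma 8 and $\hat w_\alpha(0)=0$. For almost every $k'$ it is continuous in $k$, by Lemma 9. So $K_{\alpha\alpha'}$ is continuous.

The squared Fourier transforms of the lattice functions $\varepsilon^{j/2}g_\alpha(\varepsilon\,\cdot)$ concentrate at $0$. Therefore
$$\operatorname{Var}X_\varepsilon^j(g)\to\sum_{\alpha,\alpha'}\langle g_\alpha,g_{\alpha'}\rangle K_{\alpha\alpha'}(0).$$
By $L^2$ approximation, it suffices to treat indicators of boxes.

We use induction on $j$, taking $x_j$ as time. Then $g$ is a step function of time. Its values have the form $h(y',z)=\sum_\alpha h_\alpha(y')w_\alpha(z)$, with $y'\in\mathbb R^{j-1}$. Apply Lemma 10 to
$$V^\varepsilon(h)=\varepsilon^{(j-1)/2}\sum_{y',z}h(\varepsilon y',z)\cdot\phi_{(y',0,z)}.$$
The sequence $V_t^\varepsilon(h)$ has a continuous spectral density $\sigma_\varepsilon(s)$. These densities converge uniformly to
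$$\sigma(s)=\sum_{\alpha,\alpha'}\langle h_\alpha,h_{\alpha'}\rangle K_{\alpha\alpha'}(0,s).$$
Fejér's theorem gives (H2), with $v(h)=\sigma(0)$.

For $j=1$, the variable $V^\varepsilon$ does not depend on $\varepsilon$. So (H3) follows from Lemma 7 and the ergodic theorem. For $j>1$, every finite linear combination of the $V_t^\varepsilon(h)$ is of the form $X_\varepsilon^{j-1}$. Thus (H3) follows from the induction hypothesis.

It remains to check (H1). Here $W=V^\varepsilon(h)$, so $\sigma_\varepsilon(s)=\int P_\lambda(s)\,d\rho^\varepsilon$ for $0<s<\pi$. There are no atoms at $\lambda=\pm1$. Fatou's lemma gives
$$\int\frac{2-\omega}{\omega}\,d\rho^\varepsilon=\int P_\lambda(0)\,d\rho^\varepsilon\le\sigma_\varepsilon(0).$$
Since the masses of $\rho^\varepsilon$ are bounded, so are those of $\kappa^\varepsilon$.

For small $\delta$, the difference $P_\lambda(0)-P_\lambda(\sqrt\delta)$ is at least $1/(2\omega)$ when $\omega\le\delta$. It is at least $-C\delta$ for every $\lambda$. Consequently
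$$\kappa^\varepsilon([0,\delta])\le2\big(\sigma_\varepsilon(0)-\sigma_\varepsilon(\sqrt\delta)\big)+C\delta.$$
Continuity of $\sigma$ proves (H1). ∎

### 5.2 The normal coordinate

Write $x=(y,t)\in\mathbb Z^{d-1}\times\mathbb Z$ and $k=(p,s)$. Let $\mathcal V$ be the space of functions $g:\mathbb R^{d-1}\to\mathbb R^N$ whose Fourier transform is smooth and compactly supported away from $0$. Let $|\nabla|$ be the Fourier multiplier $|p|$. Define
$$\phi_t^\varepsilon(g)=\varepsilon^{(d-1)/2}\sum_yg(\varepsilon y)\cdot\phi_{(y,t)},\qquad V^\varepsilon(g)=\phi_1^\varepsilon(g)-\phi_0^\varepsilon(g)+\varepsilon\,\phi_0^\varepsilon(|\nabla|g).$$

**Proposition 12.** These variables satisfy (H1)–(H3), with $v(g)=\int g^{\mathsf T}Ag$.

*Proof.* Put $b(y)=\varepsilon^{(d-1)/2}g(\varepsilon y)$. By Poisson summation, its lattice Fourier transform is supported where $|p|\asymp\varepsilon$. The spectral density of $V_t^\varepsilon(g)$ is
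$$\sigma_\varepsilon(s)=\int\big|e^{is}-1+|p|\big|^2\;\hat b(p)^*\widehat G(p,s)\hat b(p)\frac{dp}{(2\pi)^{d-1}}.\tag{10}$$
It is uniformly bounded by Lemma 8. For $0<|s|<\pi$, it converges to $|e^{is}-1|^2\int g^{\mathsf T}\widehat G(0,s)g$. This tends to $v(g)$ as $s\to0$. Dominated convergence and Fejér's theorem give (H2).

The last term of $V^\varepsilon(g)$ has variance $O(\varepsilon)$. Finite linear combinations of the increments $\phi_{t+1}^\varepsilon(g)-\phi_t^\varepsilon(g)$ are covered by Proposition 11 with $j=d-1$. This proves (H3).

Condition (H1) expresses the decoupling of the oscillator. For each Borel set $B$, the quantity $\kappa^\varepsilon(B)^{1/2}$ is a seminorm in $g$. We may therefore treat one spin component at a time and use the scalar notation of Section 3, with $n=e_d$.

Put $r=|p|$. By (3),
$$\langle W,T^tW\rangle=\int|\hat b(p)|^2\int\lambda^t(\omega-r)^2\,d\rho_p\,\frac{dp}{(2\pi)^{d-1}}.$$
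Since $r\asymp\varepsilon$, it suffices to show that the measures
$$d\nu_p=\frac{(\omega-r)^2}{\omega+r}\,d\rho_p=\Big(\omega+r-\frac{4r\omega}{\omega+r}\Big)d\rho_p\tag{11}$$
have bounded mass and satisfy $\lim_{\delta\downarrow0}\limsup_{p\to0}\nu_p([0,\delta])=0$. Here $p$ ranges over the full-measure set where (3) holds.

By (6), Lemma 8 and the substitution $s=ru$,
$$r\,c_p(t)\to\int_{\mathbb R}\frac{a\,e^{iu\tau}}{1+u^2}\frac{du}{2\pi}=\frac a2e^{-\tau}\qquad\text{when }r\to0,\ rt\to\tau\ge0.$$
In particular, the mass of $r\rho_p$ tends to $a/2$. Choose odd integers $t$ with $rt\to1$. Expanding the square gives
$$\int(\lambda^t-e^{-1})^2\,r\,d\rho_p\to0.$$
Since $\lambda\mapsto\lambda^t$ is increasing, $r\rho_p$ concentrates where $\omega/r\to1$. Thus, for fixed $\delta>0$,
$$\int_{\omega\le\delta}r\,d\rho_p\to\frac a2,\qquad\int_{\omega\le\delta}\frac{4r\omega}{\omega+r}\,d\rho_p\to a.\tag{12}$$

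Lemma 8 gives $\int\omega\,d\rho_p=c_p(0)-c_p(1)\le1/(2\beta)$. So the masses of $\nu_p$ are bounded.

Finally, for $\omega\le\delta<1$ we have $P_\lambda(\sqrt\delta)\ge\omega(2-\delta)/(\delta^2+\delta)$. Hence
$$\int_{\omega\le\delta}\omega\,d\rho_p\le\frac{1+\delta}{2-\delta}\,\delta\,\widehat G(p,\sqrt\delta).\tag{13}$$
The right side tends to $a/2$ when first $p\to0$ and then $\delta\to0$. Combining (11)–(13) gives
$$\lim_{\delta\downarrow0}\limsup_{p\to0}\nu_p([0,\delta])\le\frac a2+\frac a2-a=0.\qquad∎$$

### 5.3 Proof of Theorem 1(b)

Let $U(y,t)=\sum_\alpha\chi_\alpha(t)g_\alpha(y)$ be a finite sum, with $\chi_\alpha\in C_c^\infty(\mathbb R)$ and $g_\alpha\in\mathcal V$. The uniform bound on (10) lets us approximate the $\chi_\alpha$ by step functions. Lemma 10 and Proposition 12 then give
$$\varepsilon^{1/2}\sum_tV_t^\varepsilon(U(\cdot,\varepsilon t))\ \Longrightarrow\ \mathcal N\Big(0,\int U^{\mathsf T}AU\Big).$$
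By summation by parts, the left side equals $\Phi_\varepsilon(f_\varepsilon)$, where
$$f_\varepsilon(y,t)=\frac{U(y,t-\varepsilon)-U(y,t)}\varepsilon+|\nabla|U(y,t).$$
These functions converge in Schwartz space to $f=(-\partial_t+|\nabla|)U$.

By part (a), $\|\Phi_\varepsilon(h)\|_2$ is bounded by a fixed Schwartz norm of $h$, uniformly for $\varepsilon\le1$. Also by (a), $\operatorname{Var}\Phi_\varepsilon(h)$ converges to the expression in (b) for every Schwartz $h$. Since $\hat f=(|p|-is)\hat U$, the convergence in law follows for $f$.

The multiplier $|p|-is$ has modulus $|k|$, and the functions $U$ are dense in $L^2$. So the functions $f$ are dense for the norm $(\int|\hat f|^2|k|^{-2}dk)^{1/2}$. Approximation in this norm proves convergence in law for every Schwartz function. Linearity gives joint convergence, and (2) gives convergence of all moments. ∎

## 6. The generator and the transverse covariance

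### 6.1 The canonical pair

Let $\Omega$ be an antisymmetric $N\times N$ matrix. Let $L_x$ denote differentiation along the rotation $S_x\mapsto e^{t\Omega}S_x$. For real $h\in C_c^\infty(\mathbb R^d)$, put $L=\varepsilon^{(d-2)/2}\sum_xh(\varepsilon x)L_x$. The fluctuation of the generator is
$$Q_\varepsilon(h)=LH=\beta\varepsilon^{(d-2)/2}\sum_{\{x,y\}}\big(h(\varepsilon y)-h(\varepsilon x)\big)\,\Omega S_x\cdot S_y,$$
where the sum is over edges. Relative to the usual normalization $\varepsilon^{d/2}$, the factors in $Q_\varepsilon$ and $\Phi_\varepsilon$ are inverse to each other, as in [MV].

**Proposition 13.** The pair $(Q_\varepsilon(h),\Phi_\varepsilon(f))$ converges in law to a centred Gaussian pair with
$$\operatorname{Var}Q(h)=\beta e_\Omega\int|\nabla h|^2,\qquad\mathbb E\,Q(h)\Phi(f)=\int h\,f\cdot\Omega m,$$
where $e_\Omega=\mathbb E[\Omega S_0\cdot\Omega S_{e_1}]$.

*Proof.* Integration by parts on the spheres gives the Ward identity $\mathbb E[Q_\varepsilon F]=\mathbb E[LF]$. Direct differentiation gives
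$$LQ_\varepsilon=\beta\varepsilon^{d-2}\sum_{\{x,y\}}\big(h(\varepsilon y)-h(\varepsilon x)\big)^2\,\Omega S_x\cdot\Omega S_y,$$
$$L\Phi_\varepsilon=\varepsilon^d\sum_xh(\varepsilon x)f(\varepsilon x)\cdot\Omega S_x.$$
By the mean ergodic theorem and lattice symmetry, these converge in $L^2$ to the two stated constants. Call them $v$ and $c$.

The function $\chi_\varepsilon(t)=\mathbb Ee^{i(tQ_\varepsilon+\Phi_\varepsilon)}$ therefore satisfies
$$\chi_\varepsilon'(t)=-(tv+c)\chi_\varepsilon(t)+o(1),$$
locally uniformly in $t$. Its initial value converges by Theorem 1(b). Solving the equation proves the claim. ∎

*Proof of the lower bound in Theorem 1(c).* There is nothing to prove if $m=0$ or $N=1$. Otherwise, let $e=m/|m|$, let $u\perp m$ be a unit vector, and take $\Omega=ue^{\mathsf T}-eu^{\mathsf T}$. Then $\Omega m=|m|u$ and $e_\Omega\le1$.

Apply Cauchy–Schwarz in Proposition 13 with $f=(-\Delta h)w$, where $w\in\mathbb R^N$. It gives
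$$|m|^2(w\cdot u)^2\le\beta\,w^{\mathsf T}Aw.$$
Maximizing over $u$ proves the bound. ∎

### 6.2 Proof of Theorem 1(d)

Let $\mu$ be a pure phase and $u\perp m$ a unit vector. Write $u\cdot S_x=\sigma_xr_x$, where $\sigma_x=\pm1$ and $r_x>0$ almost surely. Let $\eta$ consist of all the $r_x$ and all spin components orthogonal to $u$. Given $\eta$, the signs form a Gibbs state of the ferromagnetic Ising model with couplings $\beta r_xr_y$.

Replace this conditional law by the plus state $\langle\cdot\rangle_\eta^+$, keeping the law of $\eta$. This defines a translation-invariant measure $\mu^+$. Comparing Ising boundary conditions for each $\eta$ gives $\mu_\Lambda^+\le e^{C|\partial\Lambda|}\mu_\Lambda$ for the marginals on cubes. Hence $\mu^+$ minimizes $i+e$ and is a Gibbs state.

Its magnetization is
$$m+\mathbb E\big[r_0\langle\sigma_0\rangle_\eta^+\big]\,u.$$
Since $|m|$ is maximal and $\langle\sigma_x\rangle_\eta^+\ge0$, we have $\langle\sigma_x\rangle_\eta^+=0$ almost surely for every $x$. The plus and minus states are stochastically ordered and now have equal one-point functions. They therefore coincide, and the conditional Ising model has a unique Gibbs state. That state is invariant under spin flip.

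Thus $\mu$ is invariant under the reflection of the spins in $u^\perp$, for every $u\perp m$. These reflections generate the orthogonal group of $m^\perp$. The matrix $A$ commutes with this group, so it acts as a scalar on $m^\perp$. This completes the proof of Theorem 1. ∎
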